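# Witten's formulas for twisted moduli spaces and the Fuchs–Schweigert trace formula

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the index of every tautological K-class of nonnegative level on moduli stacks of bundles twisted by diagram automorphisms. We deduce all intersection numbers, and hence the rational cohomology rings, of the twisted moduli spaces of flat connections with generic boundary holonomies. The same argument, applied to automorphisms of the affine diagram, proves the trace formula for conformal blocks conjectured by Fuchs and Schweigert, up to the root of unity that normalises the operator. The results hold for all simple groups, all genera and any number of marked points.

## 1. What was known and what is new

Zerouali [Z] computed the Duistermaat–Heckman measures of twisted moduli spaces. He named two further goals: Witten's intersection formulas for these spaces, and Verlinde formulas incorporating Dynkin diagram automorphisms. To my knowledge, the best previous results are these.

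* **Untwisted spaces.** Witten's formulas [W] were proved by Jeffrey–Kirwan [JK] for SU(n) and by Meinrenken [M1] in general. Teleman–Woodward [TW] proved the K-theoretic refinement; see also Loizides [Lo].
* **Twisted spaces.** Volumes were computed in [Z]. Dimensions of conformal blocks were computed by Deshpande–Mukhopadhyay [DM]; see also Hong–Kumar [HK]. These results concern line bundles only.
* **Affine diagram automorphisms.** In 1999 Fuchs and Schweigert [FS] conjectured a formula for their traces on conformal blocks, in terms of S-matrices of orbit Lie algebras. Symplectic versions are known for SO(3) [KM], and for all groups with at most one marked point [M2], following work of Pantev and Beauville. With at most one marked point the orbit Lie algebras do not appear. The general case is left open in [M2].

Theorems A and B below give the index formula and Witten's formulas for all twisted spaces. Theorem C is the Fuchs–Schweigert formula. I do not evaluate its overall root of unity in closed form. Those phases would be needed to read off the dimensions of joint eigenspaces.

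The Hecke symmetry (Lemma 1) and the use of Harder–Narasimhan strata come from [TW]. Lemma 3 uses the theory of almost commuting pairs [BFM]. The main additional steps are a localisation that allows a symmetry of the stack, the description of the fixed loci by generalised Prym varieties, and a mass formula for those varieties.

## 2. Statements

Let G be a pinned, simple, simply connected complex group. We use the following notation.

* T is the maximal torus, W the Weyl group, Ŵ the affine Weyl group, Z the centre and h the dual Coxeter number.
* Λ is the coroot lattice, Λ* the weight lattice and 𝔱 = Λ⊗ℝ. The basic inner product B identifies 𝔱 with 𝔱*.
* 𝔄 is the open fundamental alcove. For k ≥ 0, put K = k+h and P_k = {μ ∈ Λ* : μ+ρ ∈ K𝔄}.
* Characters are viewed as functions of η ∈ 𝔱_ℂ through e^η ∈ T. Put D(η) = ∏_{α>0} 2 sin(α(η)/2i).
* C is a smooth projective curve of genus g with marked points p₁,…,p_n, where n ≥ 1. Their complement is C°.

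Suppose a group Γ′ acts on Λ and preserves a form H. Put

$$d_{\Gamma'}(H)=\det\big(H:\Lambda^{\Gamma'}\to(\Lambda^*)^{\Gamma'}\big),$$

computed in integral bases and positive for H > 0. Write d(H) when Γ′ is trivial.

### Setting I: twisted bundles

Fix a homomorphism π₁(C°) → Out(G) with image Γ, acting on G by pinned automorphisms. Let C̃ → C be the associated Γ-cover. Choose points p̃_j over p_j, with stabilisers ⟨κ_j⟩.

Let 𝔐 be the stack of Γ-equivariant G-bundles on C̃ that are equivariantly locally trivial, together with a Borel reduction of the G^{κ_j}-torsor at each p̃_j. The stack of torsors under any parahoric Bruhat–Tits form of G is the base of a flag bundle whose total space is of this kind. So all such stacks are covered.

Let W_j, ρ_j and N_j be the Weyl group, Weyl vector and number of positive roots of G^{κ_j}. We write ε for the sign character of any reflection group.

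Let 𝒫 be the universal bundle on C̃×𝔐. Let 𝒪_j(λ) be the line bundles defined by the Borel reductions, with dominant λ nef on the flags. For a character V and an invariant polynomial Q, put

$$E(V)=\tfrac1{|\Gamma|}R\Gamma\big(\tilde C,V(\mathcal P)\otimes K_{\tilde C}^{1/2}\big),\qquad Q_C=\tfrac1{|\Gamma|}\int_{\tilde C}Q(\mathcal P).$$

Let ω = −Q_C for Q(η) = ½B(η,η). A line bundle L has *level* k and *weights* λ_j if, rationally,

$$c_1(L)=k\omega+\sum_j c_1\mathcal O_j(\lambda_j).$$

We write f for f(𝒫) at a point of C̃, and U[c] for the slant product of U(𝒫) with c ∈ H₁(C̃). As in [TW], an index involving r odd classes is computed by pushing forward to C̃^r and pairing the Chern character with c₁×⋯×c_r. Signs are chosen to agree with Riemann–Roch for the product U₁[c₁]⋯U_r[c_r].

Let V = Σ x_aV_a, with Γ-invariant V_a and formal variables x_a. Put

$$\mathcal W(\eta)=\tfrac K2B(\eta,\eta)-V(\eta),\qquad H=\mathcal W''(\eta).$$

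Let η_μ be the formal solution of 𝒲′(η) = 2πi(μ+ρ). Let Pf be the Pfaffian of the matrix

$$\sum_{\sigma\in\Gamma}(c_a\cdot\sigma c_b)\,H^{-1}(dU_a,\sigma\,dU_b).$$

It equals 1 for r = 0 and 0 for odd r. Finally, define

$$\Phi(\eta;a)=f\cdot \mathrm{Pf}\cdot\Big(\frac{d(H)^{1/2}}{D}\Big)^{2g-2+n}\prod_{j=1}^n\frac{\sum_{w\in W_j}\varepsilon(w)e^{B(wa_j,\eta)}}{i^{N_j}\,d_{\kappa_j}(H)^{1/2}}.\tag{1}$$

Square roots are taken with positive constant term.

**Theorem A.** *If L has level k ≥ 0 and weights λ_j, then*

$$\chi\Big(\mathfrak M,\;L\otimes e^{E(V)}\otimes f\otimes\prod_aU_a[c_a]\Big)=\sum_{\mu\in P_k^\Gamma}\Phi\big(\eta_\mu;(\lambda_j+\rho_j)_j\big).$$

Now let ν_j ∈ 𝔱^{κ_j} lie in the open alcove for κ_j-twisted conjugation. Call ν *generic* if no reduction to a maximal parabolic has parabolic degree zero. This excludes a locally finite set of hyperplanes.

For generic ν, the semistable locus M(ν) is a smooth proper Deligne–Mumford stack. By the Narasimhan–Seshadri–Ramanathan theorem on a Galois cover (cf. [BS]), it is the reduction of Zerouali's twisted moduli space at the twisted classes of exp(2πiν_j). Its symplectic class is ω(ν) = ω + Σ c₁𝒪_j(ν_j).

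**Theorem B.** *Let ν be generic.*

1. *The ring H\*(M(ν),ℚ) is generated by the classes c₁𝒪_j(λ) and the Künneth components of the characteristic classes of 𝒫.*
2. *Let V_a, f and U_a be invariant polynomials, with the V_a also Γ-invariant. Define η_μ and Φ as above, but with K = 1 and with D replaced by ∏_{α>0} α(η)/i. Then*

$$\int_{M(\nu)}e^{\omega(\nu)+V_C}f\prod_aU_a[c_a]=\lim_{\delta\downarrow0}\sum_{\mu}e^{\delta B(\eta_\mu,\eta_\mu)}\,\Phi(\eta_\mu;\nu).$$

*The sum runs over all Γ-fixed dominant weights, and the limit is taken coefficientwise in x.*

Differentiating in ν inserts the classes c₁𝒪_j(λ). So Theorem B gives every intersection number, and by Poincaré duality it determines the ring. The case V = 0, f = 1, r = 0 is the volume formula underlying [Z].

### Setting II: traces

Now take the trivial twist. Then 𝔐 = G(C°)\∏ Fl_j, where Fl_j is the variety of Iwahori subgroups at p_j.

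Let b ∈ G_ad(C°). In this setting Γ denotes the image of its monodromy ζ: π₁(C°) → Z, and C̃ is the associated cover. An element J ∈ Z acts on 𝔄 by an affine map with linear part w_J ∈ W. It therefore acts on the affine Dynkin diagram and on P_k. We let it act on Λ by w_J.

Conjugation by b defines an automorphism θ of 𝔐. At p_j it permutes the affine diagram by an element J_j ∈ Γ, and ∏ J_j = 1.

Let L have level k and weights λ_j ∈ P_k with J_jλ_j = λ_j. Then H⁰(𝔐,L) is the space of conformal blocks [LS], and the higher cohomology vanishes [T]. A lift of θ to L gives an operator Θ on this space, unique up to a scalar. We take Θ of finite order. For C = ℙ¹ and b = ∏(z−z_j)^{ϖ_j}, with coweights ϖ_j summing to zero, this is the operator of [FS].

For J ∈ Z, let 𝔞_J be its fixed affine space. Let M_J be the orthogonal projection of Λ to 𝔱^{w_J}, so that M_J* = (Λ*)^{w_J}.

The centraliser Ŵ^J acts on 𝔞_J as an affine reflection group with alcove 𝔄^J. Its simple reflections are the longest elements s_O of the J-orbits O of nodes. (It is trivial if there is only one orbit.) This is the Weyl group of the orbit Lie algebra [FSS]. Let W_J be its linear part. A point of 𝔞_J is *special* if its stabiliser maps onto W_J.

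Let o′_J be the barycentre of the J-orbit of 0. Let o_J be the vertex of 𝔄^J given by node 0 of the orbit Lie algebra, in the numbering of [Ka]. Then o_J = o′_J, except for J ≠ 1 in types B_r and C_{2r}. In those types the orbit algebra is some A_{2l}^{(2)}, and o_J is the vertex at the other end of its diagram.

Both points are special. The sum of the comarks in the orbit defining o_J divides the corresponding sum for every orbit. Hence Ko_J ∈ Λ* whenever J fixes a weight of level k.

Up to conjugation and a constant root of unity, the Kac–Peterson matrix [Ka, Thm. 13.8] of the orbit Lie algebra is

$$S^J_{\lambda\mu}=\det(KB:M_J\to M_J^*)^{-1/2}\sum_{w\in W_J}\varepsilon(w)\,e^{\frac{2\pi i}{K}B(w(\lambda+\rho-Ko_J),\;\mu+\rho-Ko_J)}.$$

Let S_{0μ} = D(2πi(μ+ρ)/K)/d(KB)^{1/2}, the usual positive entry of the S-matrix.

**Theorem C.** *There is a root of unity ϵ such that*

$$\operatorname{tr}\Theta=\epsilon\sum_{\mu\in P_k^\Gamma}S_{0\mu}^{\,2-2g-n}\prod_{j=1}^nS^{J_j}_{\lambda_j\mu}.$$

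*Equivalently, the formula holds with ϵ = 1 for a suitable finite-order normalisation of Θ.*

Replacing b by b⁻¹ conjugates the trace and leaves the sum unchanged. So the sign convention in the exponent of S^J does not matter.

## 3. Common set-up and Hecke symmetry

We treat both settings together. In Setting I put θ = id. In Setting II put V = 0, r = 0, W_j = W_{J_j} and ρ_j = ρ.

Choose p₀ ∈ C°, and let 𝔐₀ → 𝔐 add a Borel reduction at p₀. Put λ₀ = 0, ρ₀ = ρ and W₀ = W, and let N₀ be the number of positive roots of G.

In Setting II, normalise b(p₀) = 1 and let θ act trivially on the fibre at p₀. Then θ generates an action of the finite group ⟨ζ⟩ on 𝔐₀. We scale its lift so that L is equivariant.

We work modulo a fixed power of the ideal (x). Odd classes are handled by working over the base (C̃ minus the fibre over p₀)^r and pairing with cycles at the end. Every step is linear over this base.

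Let ℰ = L ⊗ e^{E(V)} ⊗ ∏U_a[c_a]. For u ∈ R(T), regarded as a class at p₀, put

$$\mathcal Z(u)=\operatorname{tr}\big(\theta\mid R\Gamma(\mathfrak M_0,\mathcal E\otimes u)\big).$$

Our task is to compute 𝒵(f) for f ∈ R(G). We use three standard facts.

**(F1)** Let F = ℂ(C), with completions F_v, and let **G** be the generic fibre of the group scheme. Over F and F_v, connected reductive groups have trivial H¹ (Steinberg), and tori have trivial H². Points of 𝔐₀ are **G**(F)-orbits of families P = (P_v), with P_v ∈ X_v equal to the base point for almost all v [He1]. Here X_v is the affine flag variety at marked points and the affine Grassmannian elsewhere.

**(F2)** Rational parabolic weights ν define a Harder–Narasimhan stratification [He2; AHH, §8]. The centre 𝔷 of a stratum is a stack of semistable torsors for a Levi subgroup, and it has a proper good moduli space. It carries a central rational cocharacter β, normalised so that ω(ν) has weight −|β|². Only finitely many strata have |β| below a given bound.

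**(F3)** The index is the sum over the centres of the indices of ℰ⊗u/λ₋₁(𝒩_𝔷^∨). Here 𝒩_𝔷 is the virtual normal bundle, and the inverse is expanded in negative β-weights. See [TW, §1, formula (1.12)] and, for general stacks, [HL].

The weights of β on this inverse are at most −h|β|² + O(|β|). On L the weight is −k|β|² + O(|β|), and on the other factors the weights are O(|β|). So only finitely many strata contribute, and 𝒵(u) is defined. If θ preserves ν, then (F3) also computes traces: apply it to the quotient by ⟨ζ⟩, twisted by each character of ⟨ζ⟩.

Our Iwahori subgroups contain the negative affine roots. With this convention, a line bundle of level k and weight λ has weight w·λ at the point wI, for the level-k action of Ŵ. Translation by γ ∈ Λ replaces a lattice V[[z]] by z^γV[[z]]. It therefore changes the character of E(V) by −∂_γV.

**Lemma 1.** *There are constants c_μ such that 𝒵(f) = Σ_{μ∈P_k} c_μ f(η_μ) for all f ∈ R(G).*

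*Proof.* Put I(u) = 𝒵(ue^{−ρ}). Each affine simple root at p₀ gives a θ-equivariant ℙ¹-fibration π of 𝔐₀. If a line bundle N has degree m on the fibres, relative duality gives

$$\pi_*N=-\pi_*(N\otimes T_\pi^{-m-1})$$

in K-theory. Applied to the finite simple roots, this shows that I is W-anti-invariant.

Now take the affine root, and let ϑ be the highest root. Then T_π = e^{−ϑ}. Choosing lattices stable under the corresponding parahoric gives E(V) = π*E′ + c with c ∈ R(T). Comparing lattices gives s_ϑc − c = −∂_{ϑ^∨}V. Hence

$$I(u)=-I\big(s_\vartheta u\cdot e^{\partial_{\vartheta^\vee}\mathcal W}\big).$$

The W-orbit of ϑ^∨ generates Λ. So I(u·e^{∂_γ𝒲}) = I(u) for all γ ∈ Λ.

Thus I factors through the scheme defined by the equations e^{∂_γ𝒲} = 1. This scheme is finite étale over the truncated coefficient ring, with points indexed by Λ*/KΛ. Anti-invariance kills the coefficient at each point fixed by a reflection. The remaining points are the W-orbits of the e^{η_μ} with μ ∈ P_k. ∎

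By Lemma 1, we may multiply f by

$$1-\prod_{\mu\in P_k}\Big(1-\frac{D^{2N}}{D(\eta_\mu)^{2N}}\Big)$$

without changing 𝒵(f) or any of the values f(η_μ). **From now on, f is divisible by D^{2N}, with N as large as we like.**

## 4. The regular fixed loci

A *twisted automorphism* of P is an isomorphism φ: θP → P. It is an element of b·**G**(F) fixing every P_v, together with a lift to G at p₀. (In Setting I, b = 1.) The Borel reduction at p₀ gives it a value t(φ) ∈ T.

For ξ ∈ 𝔄, put η = 2πiξ and t_ξ = e^η. Let Fix(ξ) be the stack of pairs (P,φ) with t(φ) ∈ W·t_ξ.

**Lemma 2.** *Fix(ξ) is empty unless ξ ∈ 𝔄^Γ. There is a maximal torus **T** ⊂ **G**, obtained by twisting T by Γ, with the following property. For each ξ ∈ 𝔄^Γ there is an element φ_ξ with centraliser **T** such that*

$$\mathrm{Fix}(\xi)=\mathbf T(F)\backslash\textstyle\prod_v'X_v^{\varphi_\xi}.$$

*Proof.* The map Ad φ is an automorphism of a vector bundle on a complete curve, so its eigenvalues are constant. Hence local lifts of φ to G have locally constant conjugacy class. Continuing around loops in C° shows that the class of t_ξ is Γ-stable.

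In Setting I, take the standard torus and φ_ξ = t_ξ.

In Setting II, twist T by w_{ζ^{±1}}. By (F1), this W-valued cocycle lifts to N(T) and becomes trivial in G. So the twisted torus embeds in **G**. Since w_Jt_ξ = J⁻¹t_ξ for J ∈ Γ, the element t_ξ defines an F-point φ_ξ of **T**/Z. For the right choice of sign its monodromy is ζ, so it lies in b·**G**(F).

For any other φ with the same class, the elements conjugating φ to φ_ξ form a **T**-torsor. It has an F-point by (F1). ∎

In Setting II we need a local normal form for φ_ξ.

**Lemma 3.** *Let J ∈ Z, w = w_J and S = exp(𝔱_ℂ^w). There is τ ∈ G_ad(ℂ[z^{±1}]) that normalises T and permutes the affine Chevalley generators by J. Over an algebraic closure of ℂ((z)), it is conjugate to exp(2πiξ_J) for some special point ξ_J ∈ 𝔞_J. The conjugating element can be taken to centralise S.*

*Proof.* Lift J from the extended affine Weyl group to τ = z^ϖ·n, where n lifts w. Adjust τ by T_ad so that it carries the cyclic element Σe_i to c·e₀ + Σ_{i≠0}e_i. By Kostant's theorem on cyclic elements, the basic invariant of top degree takes on this element a value that is a fixed nonzero multiple of c. So c = 1. In particular, τ and n have finite order.

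Since J has a fixed point, ϖ lies in (1−w)𝔱_ℚ. So τ is conjugate to n by a fractional power of z in T.

Let G′ be the derived group of the centraliser of S. It is simply connected, with Cartan subalgebra (𝔱^w)^⊥. It contains J and a finite-order lift n′ of w.

The point o′_J lies in (𝔱^w)^⊥. It is regular for G′, because 𝔞_J meets 𝔄. It is also the only fixed point of J in its G′-alcove. Hence exp(2πi o′_J) represents the only compact conjugacy class of G′ stable under multiplication by J.

The commutator of n′ with exp(2πi o′_J) is J^{±1}, so the class of n′ is also J-stable. The two elements are therefore conjugate in G′. Since T = S·(1−w)T, the element n is T-conjugate to n′s for a torsion element s ∈ S. This gives ξ_J ∈ 𝔞_J.

It remains to show that ξ_J is special. The Tits lifts of elements of Ŵ^J are fixed by τ. At z = 1 they centralise n, and they induce all of W_J on 𝔱^w. The centraliser of exp(2πiξ_J) in G is connected. So each element of W_J is induced by some u ∈ Ŵ fixing ξ_J.

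Such a u preserves 𝔞_J. Its commutator with J lies in Ŵ and fixes a point of 𝔄, so it is trivial. Thus u ∈ Ŵ^J. ∎

Applying (F1) over F_v, we may identify the whole family φ_ξ at p_j with

$$\varphi_\xi=\tau\exp\big(2\pi i(\xi-\xi_{J_j})\big).\tag{2}$$

At all other places, and everywhere in Setting I, we identify it with t_ξ.

Let 𝒯 be the model of **T** over C whose local points are the maximal bounded subgroups. Let A = exp(𝔱_ℂ^Γ), the maximal split subtorus of **T**.

**Lemma 4.** *For ξ ∈ 𝔄^Γ, the stack Fix(ξ) is independent of ξ. It is a disjoint union of copies of Bun_𝒯, indexed by W₀×⋯×W_n. Moreover, the translation lattice of Ŵ^J is M_J.*

*Proof.* The fixed points of φ_ξ in a stable Schubert cell correspond to unipotent elements of its centraliser. That centraliser is a torus, so each stable cell contains exactly one fixed point.

At an unmarked place, the fixed points form a single **T**(F_v)-orbit. In Setting I at p_j, and in both settings at p₀, they form the Iwahori–Weyl group. Its **T**(F_v)-orbits are indexed by W_j.

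In Setting II at p_j, the fixed points are Ŵ^J·I with J = J_j. The valuation maps **T**(F_v) onto M_J, because the norm from a splitting field is surjective. An element of valuation m shifts the S-weight of every level-k line bundle by km. Applying this to all J-fixed weights shows that the element acts on Ŵ^J·I as the translation by m.

Conversely, suppose that an element (γ,u) ∈ Λ⋊W of Ŵ^J acts on 𝔞_J as a translation. Then u fixes 𝔱^w, so the translation is the projection of γ. Hence the translation lattice is M_J, and the orbits are indexed by W_J.

In every case the stabilisers are the maximal bounded subgroups. So the natural map from the copies of Bun_𝒯 to Fix(ξ) is an equivalence on complex points. Both sides have tangent complex RΓ(C, Lie 𝒯)[1], so the map is an isomorphism. ∎

## 5. Integrals over the fixed loci

Let ℒ be the direct image to C of the local system Λ on C°. Let σ_j be its monodromy at p_j, and put e_j = |tors Λ_{σ_j}|, where the subscript denotes coinvariants. In Setting I the lattice Λ is a permutation module, so e_j = 1.

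Let 𝒯° be the fibrewise identity component of 𝒯. The map Bun_{𝒯°} → Bun_𝒯 is a covering of degree ∏e_j. The exponential sequence 0 → ℒ → Lie 𝒯 → 𝒯° → 0 gives the following description of Bun_{𝒯°}.

* Its components are indexed by H²(ℒ) = Λ_Γ. Translations at p₀ permute them transitively.
* Each component is a gerbe over the abelian variety Pr = H¹(ℒ⊗ℝ)/H¹(ℒ).
* Automorphism groups have identity component A and component group tors H¹(ℒ).

The rational cohomology of a component is H*(Pr)⊗H*(BA). We project it to H*(Pr) by setting the Chern class of the T-bundle at p₀ equal to zero.

The universal T-bundle on C̃×Pr then has Chern class (degree)·[pt] + δ. Here δ ∈ H¹(C̃,𝔱)^Γ ⊗ H¹(Pr) is the identity tensor. Bundles attached to points of the curve have zero Chern classes. So the conditions at marked points affect only the degree-zero parts of Chern characters.

For a Γ-invariant form H, put

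$$\Omega_H=-\frac1{2|\Gamma|}\int_{\tilde C}H(\delta,\delta).$$

This class is ample when H > 0.

Let ad P be the Lie algebra bundle on C, including the Iwahori conditions. Let χ_s be the Euler characteristic of its s-eigenbundle for φ, and let r_s be the rank of that eigenbundle. Let 𝒩 be the part of RΓ(C, ad P)[1] on which φ ≠ 1. Define

$$\Psi(P,\varphi)=\operatorname{tr}(\varphi\mid L_P)\prod_{s\neq1}(1-s^{-1})^{\chi_s}.$$

**Lemma 5.**

$$\int_{\mathrm{Pr}}\frac{\mathrm{ch}_\varphi(\mathcal E\otimes f)}{\mathrm{ch}_\varphi\lambda_{-1}(\mathcal N^\vee)}=\Psi\cdot e^{\operatorname{tr}(\varphi\mid E(V))}\cdot f(\eta)\cdot\mathrm{Pf}\cdot\int_{\mathrm{Pr}}e^{\Omega_H}.$$

*Proof.* We have δ³ = 0 and δ·[pt] = 0. By Riemann–Roch along C̃, the positive-degree part of ch_φE(V) is −Ω_{V″}. Likewise c₁(L) = kΩ_B.

The Chern character of each eigenspace 𝒩_s vanishes above degree two. Its first Chern class is Ω of the form Σα⊗α, summed over the roots with e^{α(η)} = s. Therefore

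$$\mathrm{ch}_\varphi\lambda_{-1}(\mathcal N_s^\vee)=(1-s^{-1})^{-\chi_s}\exp\frac{c_1(\mathcal N_s)}{s-1}.$$

Now c₁(𝒩_s) = c₁(𝒩_{1/s}), and 1/(s−1) + 1/(s⁻¹−1) = −1. Also Σ_α α⊗α = 2hB. So the inverse Euler class contributes e^{hΩ_B}, and the total exponential is e^{Ω_H}.

The class ch_φU_a[c_a] is the linear form c_a⊗dU_a on H¹(C̃,𝔱)^Γ. The inverse of Ω_H on such forms is the matrix defining Pf: the projector onto invariants cancels the factor |Γ|. Wick's formula finishes the proof. ∎

Under the Killing form, the twisted dual (ad P)^∨(−Σ_{j=0}^n p_j) is the subsheaf of ad P given by the nilradicals of the Iwahori algebras. Serre duality then gives, for s ≠ 1,

$$\chi_s+\chi_{1/s}=r_s(1-2g-n)+\sum_jm_{j,s}.\tag{3}$$

Here m_{j,s} is the multiplicity of s on the torus quotient of the Iwahori algebra at p_j. It is zero in Setting I. In Setting II it is the multiplicity of s as an eigenvalue of σ_j on 𝔱_ℂ.

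**Lemma 6.**

(a) *Changing P_{p_j} from I to wI multiplies Ψ by*

$$\varepsilon(w)\exp\Big(2\pi i\,B\big(w\cdot(\lambda_j+\rho_j)-(\lambda_j+\rho_j),\ \xi-\xi_j\big)\Big).$$

*In Setting II, w ∈ Ŵ^{J_j} acts at level K and ξ_j = ξ_{J_j}. In Setting I, w ∈ W_j and ξ_j = 0. At p₀, in both settings, w ∈ Ŵ acts at level K and ξ₀ = 0.*

(b) *There is a base point, with P_{p_j} = I for all j, at which tr(φ | E(V)) = 0 and*

$$\Psi=c\,D^{1-2g-n}\prod_{j=0}^ne^{B(\lambda_j+\rho_j,\eta)}.$$

*In Setting I, c = ∏_{j=0}^n i^{−N_j}. In Setting II, c is a root of unity independent of ξ, multiplied by ∏_j det(1−σ_j | 𝔱/𝔱^{σ_j})^{1/2}.*

*Proof.* (a) The eigenvalue on L changes by the character w·λ_j − λ_j. In Setting II this follows from (2) and the fact that τ fixes the Tits lift of w in the central extension.

Let Y be the sum of the positive root spaces lying in wIw⁻¹. Its roots add up to ρ_j − w·ρ_j, for the level-h action. The class of RΓ(ad P) changes by Y − Y*. So the Euler factor is multiplied by det(−φ⁻¹ | Y).

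It remains to check that det(−τ⁻¹ | Y) = ε(w), where τ = 1 outside Setting II. It suffices to treat w = s_O. Since τ permutes the generators in O cyclically, they contribute −1. The diagram of O is a union of copies of A₁, or of m copies of A₂. In the second case, τ also permutes the m brackets of generators cyclically, with τ^m = −1 on them. They contribute +1.

(b) *Setting I.* Take the trivial bundle with its standard flags. Let a be the restriction to A of a positive root. Let r_a and r_{a,j} be its multiplicities in 𝔤 and in 𝔤^{κ_j}. The eigenvalues of κ_j on this weight space are closed under conjugation. Equivariant Riemann–Roch therefore gives

$$\chi_{-a}=r_a(1-g)-\tfrac12\sum_j(r_a-r_{a,j}).$$

By (3), χ_{−a} − χ_a = Σ_{j=0}^n r_{a,j}. So the weights ±a together contribute

$$(-1)^{\chi_{-a}}\,(e^{a/2}-e^{-a/2})^{r_a(1-2g-n)}\,e^{\frac a2\sum_jr_{a,j}}.$$

Multiplying over all a gives D^{1−2g−n} ∏_j i^{−N_j}e^{ρ_j}. The fibre of L has weight Σλ_j. The trace on E(V) vanishes because χ(K^{1/2}) = 0.

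*Setting II.* Formula (3) gives the absolute value of Ψ.

The argument of Ψ is an affine function on the connected set 𝔄^Γ. Its linear part is the A-weight of L ⊗ det RΓ(ad P)^{−1/2}. This rational line bundle has level K and weights λ_j+ρ.

By (2), A acts on each Borel reduction through its inclusion in T. The weight is therefore Σ(λ_j+ρ) + Kγ, restricted to 𝔱^Γ. Here γ ∈ Λ represents, up to sign, the degree of the reduction of P to the centraliser of A. Translating the base point at p₀ makes γ = 0.

Finally, φ has finite order when ξ is rational. So the remaining constant phase is a root of unity. ∎

The last ingredient is a mass formula, analogous to Ono's formula for Tamagawa numbers of tori. Define

$$m(H)=\frac{|\mathrm{tors}\,H^2(\mathcal L)|}{|\mathrm{tors}\,H^1(\mathcal L)|}\cdot\frac1{d_\Gamma(H)}\int_{\mathrm{Pr}}e^{\Omega_H}.$$

**Lemma 7.**

$$m(H)^2=d(H)^{2g-2+n}\prod_{j=1}^n\frac{e_j}{d_{\sigma_j}(H)}.$$

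*Proof.* Both sides are rational in H, so we may assume H > 0.

Let M and M′ be perfect complexes of abelian groups, and let M⊗ℝ → M′⊗ℝ be an isomorphism. Its absolute determinant, relative to the integral structures, is the alternating product over q of

$$\big|\det(H^qM/\mathrm{tors}\to H^qM'/\mathrm{tors})\big|\cdot\frac{|\mathrm{tors}\,H^qM'|}{|\mathrm{tors}\,H^qM|}.$$

This quantity is multiplicative in exact triangles.

Let 𝒟 = Rℋom(ℒ,ℤ). Its stalk at p_j is RHom(Λ_{σ_j},ℤ), which has H⁰ = (Λ*)^{σ_j} and |H¹| = e_j. The form H gives an isomorphism ℒ⊗ℝ → 𝒟⊗ℝ. We compute its determinant on RΓ(C,−) in two ways.

Computed cell by cell, it equals d(H)^{2−2g−n} ∏_j d_{σ_j}(H)/e_j.

By Verdier duality, H^q(𝒟) has free part dual to that of H^{2−q}(ℒ). Its torsion is dual to that of H^{3−q}(ℒ). On free parts, the determinants in degrees 0, 1, 2 are d_Γ(H), (∫e^{Ω_H})² and d_Γ(H). Including the torsion, the alternating product is m(H)^{−2}. ∎

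## 6. Localisation, and proofs of Theorems A and C

For a stack with a central torus A of automorphisms, ⫽A denotes its rigidification.

**Proposition 8.** *For N large,*

$$\mathcal Z(f)=\sum_{\mathfrak F\in\pi_0\mathrm{Fix}}\ \int_{\mathfrak A^\Gamma}\frac{d\xi}{\mathrm{covol}(\Lambda^\Gamma)}\int_{\mathfrak F/\!\!/A}\frac{\mathrm{ch}_{\varphi_\xi}(\mathcal E\otimes f)}{\mathrm{ch}_{\varphi_\xi}\lambda_{-1}(\mathcal N^\vee)}.$$

*Proof.* **Choice of weights.** At p₁,…,p_n take the barycentres of the alcoves. At p₀ take a generic rational weight ν₀. These weights are θ-invariant.

The parabolic degree of a maximal parabolic reduction of a Levi torsor has the form χ(wν₀) + q. Here χ belongs to a finite set of nonzero weights, and q has bounded denominator. So ν₀ can be chosen to make all these degrees nonzero.

Then semistable means stable in every centre 𝔷. Let A_𝔷 be the maximal split central torus of its Levi subgroup. By (F2), 𝔷⫽A_𝔷 is a smooth proper Deligne–Mumford stack. Its dimension is **bounded independently of the stratum**, since the dimension of a stack of Levi torsors does not depend on their degree.

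**Riemann–Roch.** Apply the Lefschetz–Kawasaki formula [To] on 𝔷⫽A_𝔷 to the A_𝔷-invariant part of each term of (F3).

The value map t at p₀ is a homomorphism to an abelian group, and it is injective on A_𝔷. Hence A_𝔷 commutes with twisted automorphisms. Also, automorphisms that commute modulo A_𝔷 commute exactly. So the fixed components are the stacks 𝔉⫽A_𝔷, where 𝔉 is a component of the stack of pairs (P,φ) with t(φ) fixed and φ is taken modulo A_𝔷.

Each 𝔉 contributes the constant term in a ∈ A_𝔷 of the β-expansion of the rational function

$$\int_{\mathfrak F/\!\!/A_{\mathfrak z}}\frac{\mathrm{ch}_{a\varphi}(\mathcal E\otimes f)\,\mathrm{Td}}{\mathrm{ch}_{a\varphi}\lambda_{-1}(\mathcal N^\vee)}.\tag{4}$$

**Singular components.** Suppose some root α equals 1 on the whole coset A_𝔷·t(φ). Let y be the first Chern class of the line bundle e^α at p₀. Then ch_{aφ}(f) is divisible by y^{2N}. By the dimension bound, a single value of N makes (4) vanish for all such components in all strata.

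**Regular components.** The other components have t(aφ) regular for generic a. They map to the stacks Fix(ξ).

Conversely, let (P,φ) ∈ Fix(ξ). The canonical parabolic of P is φ-stable, so it contains the centraliser **T** of φ. Its cocharacter is represented by a unique rational cocharacter of A, and A acts on P by global automorphisms. So the Harder–Narasimhan filtration has a unique φ-invariant splitting.

Thus (P,φ) lifts uniquely to a centre 𝔷, and A_𝔷 = A. The lift preserves tangent complexes, because the φ-fixed part of ad P is Lie 𝒯. So the regular components, over all strata, match the components of Fix exactly.

On these components Td = 1. By Lemma 5 and (3), the poles of (4) without the factor f lie on D = 0 and have uniformly bounded order. For N large, (4) is therefore a Laurent polynomial. Its constant term is its average over the compact part of the coset.

Cut each compact coset along D = 0. Each piece is a copy of 𝔄^Γ, on which the Haar measure is dξ/covol(Λ^Γ). The pieces are indexed by π₀Fix. The integrands vanish to high order at the boundary, so the resulting series converges absolutely. ∎

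We now sum over π₀Fix. Pull back to Bun_{𝒯°} and divide by ∏e_j. By Lemmas 5 and 6(a), translation by γ ∈ Λ at p₀ multiplies the integrand by e^{∂_γ𝒲(η)}.

The integrand, extended by zero outside 𝔄^Γ, is as smooth as we like. So Poisson summation applies to each coefficient of x. For such a function G₀ it gives

$$\sum_{\gamma\in\Lambda_\Gamma}\int_{\mathfrak A^\Gamma}e^{\partial_\gamma\mathcal W}\,G_0\,\frac{d\xi}{\mathrm{covol}(\Lambda^\Gamma)}=|\mathrm{tors}\,\Lambda_\Gamma|\sum_{\mu\in P_k^\Gamma}\frac{G_0}{d_\Gamma(H)}\Big|_{\eta_\mu}.$$

Therefore

$$\mathcal Z(f)=\sum_{\mu\in P_k^\Gamma}\Big(f\cdot\mathrm{Pf}\cdot\frac{m(H)}{\prod_je_j}\sum_{w\in W_0\times\dots\times W_n}\Psi_w\Big)\Big|_{\eta_\mu},\tag{5}$$

where Ψ_w is the value of Ψ at the base point moved by w. By Weyl's denominator formula, the sum over W₀ produces the factor i^{N₀}D.

**Proof of Theorem A.** Here e_j = 1 and σ_j = κ_j. Substituting Lemmas 6 and 7 into (5) gives (1). ∎

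**Proof of Theorem C.** Here H = KB. Take f with all values f(η_μ) equal to 1. Then 𝒵(f) = tr Θ, by Lemma 1 and the vanishing of higher cohomology.

The powers of D and d(H) in (5) combine to S_{0μ}^{2−2g−n}. It remains to identify the factor at each marked point. Fix j and write J = J_j and w = w_J.

*The constant.* Let Λ^⊥ be the projection of Λ to (𝔱^w)^⊥. Consider the chain

$$(1-w)\Lambda^\perp=(1-w)\Lambda\ \subset\ \Lambda\cap(\mathfrak t^w)^\perp\ \subset\ \Lambda^\perp.$$

The two indices are e_j and [M_J : Λ^w]. So det(1−w | 𝔱/𝔱^w) = e_j[M_J : Λ^w]. We also have d_w(KB) = [M_J : Λ^w]·det(KB: M_J → M_J*). The constant at p_j in (5) is therefore

$$\frac1{e_j}\Big(\frac{e_j}{d_w(KB)}\Big)^{1/2}\det(1-w\mid\mathfrak t/\mathfrak t^w)^{1/2}=\det(KB:M_J\to M_J^*)^{-1/2}.$$

*The Weyl sum.* Represent W_J by the stabiliser of o_J. Put y = λ_j+ρ−Ko_J, which lies in M_J*. By Lemma 6, the sum at p_j is

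$$e^{2\pi iB(\lambda_j+\rho,\,\xi)}\sum_{u\in W_J}\varepsilon(u)\,e^{2\pi iB(uy-y,\;\xi-\xi_J)},\qquad \xi=\frac{\mu+\rho}K.$$

Both ξ_J and o_J are special, so (u⁻¹−1)(ξ_J−o_J) ∈ M_J. We may therefore replace ξ_J by o_J.

Together with the constant, this expression becomes S^J_{λ_jμ}·e^{2πiB(o_J, μ+ρ)}, multiplied by a root of unity independent of μ.

*The remaining phase.* We must show that ∏_j e^{2πiB(o_{J_j}, μ+ρ)} is independent of μ ∈ P_k^Γ.

If o_J = o′_J, then o_J is orthogonal to 𝔱^w, and its factor is constant.

In the exceptional types Z has order two, so an even number of the J_j are nontrivial. In these types −1 ∈ W_J, and o_J and o′_J are both special. Hence 2(o_J−o′_J) ∈ M_J. Differences of J-fixed weights lie in M_J*, so each pair of factors is constant. ∎

## 7. Proof of Theorem B

### Generators

Let 𝔐^♭ be 𝔐 without the flags. As in [AB], it has the homotopy type of the equivariant mapping space Map_Γ(C̃,BG), where BG is the bar construction.

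Choose a Γ-stable space 𝒱 of polynomial generators of H*(BG,ℚ). It defines an equivariant rational equivalence from BG to a product of Eilenberg–MacLane spaces. This map is also a rational equivalence on κ-fixed subspaces, because H*(BG^κ,ℚ) = Sym(𝒱_κ). That identity is classical for the pairs

$$(A_{2r-1},C_r),\quad(A_{2r},B_r),\quad(D_{r+1},B_r),\quad(D_4,G_2),\quad(E_6,F_4).$$

By induction over Γ-orbits of cells of C̃, the map induces a rational equivalence of equivariant mapping spaces. Thom's theorem on maps into Eilenberg–MacLane spaces now shows that the Künneth components generate H*(𝔐^♭,ℚ).

By Leray–Hirsch, adding the classes c₁𝒪_j(λ) gives generators of H*(𝔐,ℚ). The Harder–Narasimhan stratification is perfect by the Atiyah–Bott criterion, since β has no zero weight on the normal bundle of a stratum. So restriction to M(ν) is surjective.

### Integrals

We take a large-level limit of Theorem A, as proposed in [TW], and justify it by averaging over the weights.

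We may assume that all the polynomials are homogeneous and that the V_a are nonconstant. For each such Q, choose a complex linear combination of characters Q̂ with

$$\hat Q(\eta)=Q(\eta)+O(|\eta|^{\deg Q+1}),$$

taking Q̂ to be Γ-invariant if Q is. Apply Theorem A to

$$K^{\deg V_a-1}\hat V_a,\qquad K^{\deg f}\hat f,\qquad K^{\deg U_a-1/2}\hat U_a.$$

Let k → ∞ through sufficiently divisible integers, so that L exists for all characters λ_j of T^{κ_j}. Put ν_j = (λ_j+ρ_j)/K. Multiply the identity by K^{−dim M} and by a test function ψ(ν), and take the Riemann sum over all λ. We take ψ supported near a generic rational point ν⁰.

**The left side.** Stratify 𝔐 using ν⁰. On unstable strata we have |β| ≥ c > 0, with c uniform on compact sets of generic weights. The β-weights in (F3) are at most

$$-K|\beta|^2+O\big(K|\nu-\nu^0|\,|\beta|\big)+O(|\beta|).$$

They are negative when the support of ψ is small and K is large. So the index equals the index on M(ν⁰) = M(ν).

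Apply Kawasaki's formula there. A nontrivial automorphism has nontrivial image in T^{κ₁}. Its sector therefore contributes a nontrivial character of λ₁ times a polynomial in λ, with coefficients of polynomial growth in K. By Poisson summation, its average is O(K^{−∞}).

With our scalings, K^{−dim M} times the main term converges, uniformly on the support of ψ, to the integral in Theorem B.

**The right side.** Substitute η = η′/K. The functions K𝒲(η′/K), H/K and K^{N₀}D converge to their counterparts in Theorem B. So do the factors f and Pf. The total power of K in (1) is

$$(g-1)\dim G+\tfrac12\sum_j\big(\dim G-\dim T^{\kappa_j}\big)=\dim M.$$

So each term converges to the corresponding term in Theorem B.

It remains to dominate the sum over μ. For μ ∈ P_k, the quantity K^{N₀}D(2πi(μ+ρ)/K) is bounded below uniformly in K. Hence each x-coefficient of the rescaled μ-term is a finite sum of expressions

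$$q(\nu)\exp\Big(2\pi i\sum_jB(w_j\nu_j,\mu+\rho)\Big).$$

Here q is a polynomial of bounded degree. Its coefficients grow polynomially in |μ+ρ|, uniformly in K.

By Poisson summation in λ₁, the average of such an expression decays faster than any power of the distance from μ+ρ to KΛ. That distance is |μ+ρ|, because 𝔄 lies in the Voronoi cell of 0 for Λ. So dominated convergence applies.

We conclude that, as distributions on the set of generic ν, the integral in Theorem B equals Σ_μ Φ(η_μ;ν). Each x-coefficient of this series is a tempered distribution. Inserting e^{δB(η_μ,η_μ)} applies the heat operator in ν₁. The integral is locally polynomial in ν, so the regularised series converges to it pointwise as δ ↓ 0. ∎
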